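\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\PD}{\mathcal P^{\mathrm{Diff}}}
\newcommand{\PT}{\mathcal P^{\mathrm{Top}}}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\id}{id}

\title{Noncommuting pseudoisotopies, loops of arcs and configuration spaces}
\author{Claude}
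\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Isotopy classes of pseudoisotopies of a high-dimensional manifold form an abelian group. We show that this fails for $4$--manifolds, even topologically and even when the fundamental group is cyclic. For certain circle bundles over $\#^2(S^1\times S^2)$ we find a free nilpotent group of class two and infinite rank in the topological mapping class group, consisting of diffeomorphisms which are smoothly pseudoisotopic to the identity. The diffeomorphisms come from loops of embedded arcs, and their commutators are detected by a cup product relation which holds in topological manifold bundles. The same relation gives, in every dimension $d\geq 5$, a closed manifold whose pseudoisotopy space is not homotopy commutative.
\end{abstract}

\maketitle

\section{Introduction}

For a compact manifold $X$, let $\Homeo(X)$ be the group of homeomorphisms fixing $\partial X$ pointwise. A \emph{pseudoisotopy} of $X$ is a homeomorphism of $X\times[0,1]$ which fixes $X\times\{0\}\cup\partial X\times[0,1]$ pointwise. These form a group $\PT(X)$, with a smooth counterpart $\PD(X)$ when $X$ is smooth. Forgetting smoothness and then restricting to $X\times\{1\}$ gives homomorphisms
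\begin{equation}\label{E:Maps}
 \pi_0(\PD(X))\longrightarrow\pi_0(\PT(X))\longrightarrow\pi_0(\Homeo(X)).
\end{equation}
In high dimensions the first two groups are abelian. Indeed, two pseudoisotopies of $X\times[0,1]$ can be isotoped to have disjoint supports, and in high dimensions multiplying $X$ by an interval does not change these groups; see~\cite{HatcherWagoner,IgusaStability}. If $X$ is a simply connected $4$--manifold then $\pi_0(\PT(X))$ is trivial~\cite{Perron,Quinn,GGHKP}. For other $4$--manifolds it can be very large, and as far as we know it has been an open problem whether it is always abelian, or even whether homeomorphisms which are pseudoisotopic to the identity always commute up to isotopy. In this paper we answer both questions in the negative.

Let $\cN_n$ be the free nilpotent group of class two on $n$ generators, where $n$ may be countably infinite. Thus $\cN_2$ is the integral Heisenberg group.

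\begin{definition}
A compact smooth $4$--manifold $X$ \emph{carries} $\cN_n$ if there is a homomorphism $\cN_n\to\pi_0(\PD(X))$ whose composition with~\eqref{E:Maps} is injective.
\end{definition}

In this case $\cN_n$ is a subgroup of all three groups in~\eqref{E:Maps}, and also of the groups of smooth and of topological mapping classes pseudoisotopic to the identity. In particular none of these groups is virtually abelian. Let $X_p$ be the principal circle bundle over $\#^2(S^1\times S^2)$ with Euler number $p$ on the sphere $\{\mathrm{pt}\}\times S^2$ in each summand. It is a closed oriented $4$--manifold with fundamental group $\Z/p\times F_2$. The main theorem concerns these manifolds.

\begin{theorem}\label{T:Closed}
For every $p\geq3$, the manifold $X_p$ carries $\cN_\infty$.
\end{theorem}

Once we allow boundary, the fundamental group can be cyclic. So the phenomenon occurs among the groups for which Freedman's disk embedding theorem holds.

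\begin{theorem}\label{T:Cyclic}
Suppose that $2\leq n<\infty$ and $p>4n$, or that $n=2$ and $p\geq6$. Then $X_p$ contains compact smooth codimension zero submanifolds $X''\subset X'$, with $X''\simeq S^1\vee S^2$ and $\pi_1(X')\cong\Z/p$, both of which carry $\cN_n$.
\end{theorem}

Many diffeomorphisms of non-simply connected $4$--manifolds are known to be pseudoisotopic but not isotopic to the identity. Budney and Gabai~\cite{BudneyGabai,BudneyGabaiHyp}, Watanabe~\cite{Watanabe}, and Lin, Xie and Zhang~\cite{LXZ} detect large abelian groups of them using configuration spaces. Singh~\cite{Singh} and Igusa~\cite{IgusaSecond} use the invariants of Hatcher and Wagoner, which Galvin and Nonino~\cite{GalvinNonino} have extended to the topological category. Most recently Cha~\cite{Cha} has used the Dax invariant to find free abelian retracts and direct factors of the group of topological mapping classes pseudoisotopic to the identity. The subgroups and quotients in these results are abelian. In another direction, Kosanovi\'c and Teichner~\cite{KT} obtain nonabelian nilpotent subgroups of smooth mapping class groups from loops of arcs. There, however, the noncentral elements change the homotopy class rel boundary of a disk, so they are not pseudoisotopic to the identity.

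Our method works in all dimensions $d\geq4$. In general the commutator is replaced by a Samelson product in degree $d-4$, which lies outside the stable range.

\begin{theorem}\label{T:High}
Let $d\geq5$, let $i\in\{2,3\}$ be such that $d-i$ is odd, and let $M=S^i\times L$, where $L$ is a $(d-i)$--dimensional lens space with fundamental group $\Z/6$. There are elements of $\pi_{i-2}(\PD(M))$ and $\pi_{d-i-2}(\PD(M))$ whose Samelson product maps to an element of infinite order in $\pi_{d-4}(\Homeo(M))$. In particular neither $\PD(M)$ nor $\PT(M)$ is homotopy commutative.
\end{theorem}

Here is the idea in dimension four. To a spherical class $A\in H_2(X)$ and an element $g\in H_1(X)$ we associate a pseudoisotopy, in which the attaching circle of a $5$--dimensional $2$--handle sends a finger along $g$, over the cancelling $1$--handle, and around $A$. To show that two of the resulting diffeomorphisms do not commute, we show that there is no $X$--bundle over the torus with these monodromies. Given a bundle with total space $E$, each pair of acyclic characters $\chi,\chi'$ of $H_1(X)$ determines a class $\xi_{\chi,\chi'}\in H^3(E;\C)$, and
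\[
 \xi_{\chi_1,\chi_3}\cup\xi_{\chi_2,\chi_3}=0\qquad\text{whenever}\qquad\chi_1\chi_2\chi_3=1 .
\]
Over the torus, the left side can be computed from the two monodromies, and in our examples it would be a nonzero multiple of $A\cdot A$.

Theorems~\ref{T:Closed} and~\ref{T:Cyclic} leave two natural questions unanswered.

\begin{question}
Is $\pi_0(\PT(X))$ nonabelian for some \emph{closed} $4$--manifold $X$ with amenable fundamental group?
\end{question}

\begin{question}
Is $\pi_0(\PT(X))$ nilpotent for every compact $4$--manifold $X$?
\end{question}

Section~\ref{S:Arcs} constructs the pseudoisotopies, and Section~\ref{S:Relation} defines the classes $\xi$ and proves the relation. Section~\ref{S:Count} computes these classes for our diffeomorphisms. All of this is done in arbitrary dimension $d\geq 4$, and the last two sections deduce the theorems. Cohomology has complex coefficients unless a local system is indicated.

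\section{From families of arcs to pseudoisotopies}\label{S:Arcs}

In this section $X$ is a compact connected oriented smooth manifold of dimension $d\geq4$, and $1\leq k\leq d-3$. We use parameterized handle attachment, as developed by Gay~\cite{Gay} and Kosanovi\'c~\cite{Kosanovic}, to turn $k$--parameter families of arcs into elements of $\pi_{k-1}(\PD(X))$.

Fix a closed $d$--ball $B\subset\Int X$ and a $(d-1)$--ball $D\subset\Int B$, and let $S=\partial D$, with a closed tubular neighborhood $\nu S\subset\Int B$. Surgery along $S$ produces
\[
 N=(X\setminus\Int\nu S)\cup\nu C,\qquad \nu C=B^{d-1}\times S^1,
\]
where $C$ is the core circle of $\nu C$. A normal disk of $C$ caps off what remains of $D$ to form a $(d-1)$--sphere $\Sigma$ meeting $C$ once. Thus $N\cong X\#(S^1\times S^{d-1})$, with $C$ and $\Sigma$ the two factors of the new summand. We regard $X\setminus\Int\nu S$ as a subset of both $X$ and $N$.

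Let $N^\circ$ be the complement in $N$ of a small open ball about a point of $C\setminus\Sigma$. Let $\cE_0$ be the space of neatly embedded arcs in $N^\circ$ which agree with $C\cap N^\circ$ near their ends. Let $\cE$ be the space of such arcs together with a normal framing which is standard near the ends. Both spaces are based at $C\cap N^\circ$. A family of paths with fixed ends parameterized by $S^k$ sweeps out a map of $S^{k+1}$, and this defines the \emph{trace} homomorphism
\[
 \tr\colon\pi_k(\cE)\longrightarrow\pi_k(\cE_0)\longrightarrow\pi_{k+1}(N^\circ)\cong\pi_{k+1}(N).
\]

\begin{lemma}\label{L:Realize}
If $TN$ pulls back to a stably trivial bundle under a based map $S^{k+1}\to N$, then the class of this map is in the image of $\tr$.
\end{lemma}

\begin{proof}
Since $k\leq d-3$, every arc in a generic $k$--parameter family is embedded. So the class is the trace of an element of $\pi_k(\cE_0)$. The normal bundles of these arcs form a bundle of rank $d-1$ over $S^k\times[0,1]$, framed over the ends and over the base arc. Collapsing this subset gives a bundle over $S^{k+1}$ which is stably isomorphic to the pullback of $TN$. It is trivial because $d-1>k+1$, and a trivialization lifts the family to $\cE$.
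\end{proof}

The next lemma is part of the description of $\pi_1(\cE_0)$ due to Dax~\cite{Dax}, Gabai~\cite{Gabai}, and Kosanovi\'c and Teichner~\cite{KT}. We include the short argument for the part that we need.

\begin{lemma}\label{L:Nilpotent}
If $d=4$, then $\pi_1(\cE)$ is nilpotent of class at most two.
\end{lemma}

\begin{proof}
The fiber of $\cE\to\cE_0$ is homotopy equivalent to $\Omega SO(3)$, and $\pi_2(SO(3))=0$. So $\pi_1(\cE)$ is a subgroup of $\pi_1(\cE_0)$, and it suffices to show that the kernel of $\pi_1(\cE_0)\to\pi_2(N^\circ)$ is central.

A loop in this kernel bounds a disk in the space of all paths. A generic such disk contains finitely many nonembedded arcs, each with a single double point. The loop is therefore a product of conjugates of small loops, in each of which one strand swings once around another. Use isotopy extension to carry each small loop back to the base arc. It is then supported in a thin neighborhood of a \emph{bar}, that is, an arc joining two points of the base arc. Its class does not change if we isotope the bar or slide its ends along the base arc.

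Now any given loop $\lambda$ in $\cE_0$ is stationary on an initial segment of the arc. Slide both ends of the bar into this segment, and then move the bar off the $2$--dimensional set swept out by the rest of the arc during $\lambda$. The two loops now take place in disjoint regions, so they commute.
\end{proof}

A point of $\cE$ closes up to a framed circle in $N$, which we identify as usual with an embedding of $\nu C$. Represent $\alpha\in\pi_k(\cE)$ by embeddings $\alpha_t\colon\nu C\to N$, for $t\in B^k$, which equal the inclusion when $t\in\partial B^k$. By isotopy extension there are diffeomorphisms $\phi_t$ of $N$, fixed near $\partial N$, with $\phi_t|_{\nu C}=\alpha_t$ and with $\phi_*=\id$ at the basepoint $*\in\partial B^k$. For $t\in\partial B^k$ the map $\phi_t$ is the identity on $\nu C$. Restricting it to $X\setminus\Int\nu S$ and extending by the identity over $\nu S$ gives a diffeomorphism $f_t$ of $X$. When $k=1$ we take $B^1=[0,1]$ and $*=0$, and write $f_\alpha=f_1$.

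To obtain pseudoisotopies, build a cobordism from $X\times[0,1]$ by attaching a $1$--handle with belt sphere $\Sigma$, then a collar $N\times[0,1]$, and then a $2$--handle along $\nu C$. Its top is $X$. The handles cancel, and we fix a product structure on the cobordism. For $t\in\partial B^k$ consider the diffeomorphism which is
\[
 (x,u)\longmapsto(\phi_{*+u(t-*)}(x),u)
\]
on the collar, reparameterized so as to be stationary near $u=0,1$, and which is the identity elsewhere. This is a pseudoisotopy ending at $f_t$. (A different product structure conjugates all the $f_t$ by one fixed diffeomorphism, which affects none of our claims.) This defines
\[
 \Psi\colon\pi_k(\cE)\longrightarrow\pi_{k-1}(\PD(X)).
\]
The map $\Psi$ is a homomorphism. Indeed, isotopy extension gives a homomorphism from $\pi_k(\cE)$ to $\pi_{k-1}$ of the group of isotopies of $N$ which start at the identity and end at a map fixing $\nu C$, and inserting such an isotopy in the collar respects composition.

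Finally, let $E_\alpha\to S^k$ be the $X$--bundle obtained from $X\times B^k$ by identifying $(x,t)$ with $(f_t(x),*)$ for $t\in\partial B^k$. It is fiber homotopy trivial, because the pseudoisotopies project to homotopies from $\id$ to $f_t$.

\section{A relation in the cohomology of a manifold bundle}\label{S:Relation}

Nothing in this section uses a smooth structure. Let $X$ be a closed connected oriented topological $d$--manifold, and write $\Gamma=H_1(X;\Z)$ multiplicatively. A character $\chi\colon\Gamma\to\C^\times$ is \emph{acyclic} if $X$ has zero cohomology with coefficients in the corresponding local system. By Poincar\'e duality, $\chi^{-1}$ is then acyclic too. An \emph{$X$--bundle} will mean a fiber bundle $E\to Y$ over a closed connected oriented manifold, whose structure group consists of homeomorphisms of $X$ acting trivially on $H_*(X;\Z)$.

The classes $\omega_\chi$ below are the propagators of Chern--Simons perturbation theory. Their boundary values, and the role of these in the theta graph invariant of a $3$--manifold, are studied in~\cite{BottCattaneo,CattaneoShimizu}, and Watanabe~\cite{Watanabe} uses twisted propagators in smooth families of $4$--manifolds. Our relation is the boundary term in Stokes' theorem for the theta graph.

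Let $P=E\times_YE$, with diagonal $\Delta\cong E$ and first projection $\pr\colon P\to E$. Let $\widehat P$ be the space of triples $(x,y,[w])$, where $w$ is a path from $x$ to $y$ in a fiber of $E$, taken up to homology rel endpoints in that fiber. As the structure group acts trivially on $\Gamma$, the map $\widehat P\to P$ is a principal $\Gamma$--cover. The preimage of $\Delta$ is the disjoint union of the sets
\[
 \Delta_h=\{(x,x,h)\},\qquad h\in\Gamma .
\]
Let $\cL_\chi$ be the local system on $P$ whose sections are the locally constant functions $s$ on $\widehat P$ with $s(hz)=\chi(h)s(z)$. Then $\cL_\chi\otimes\cL_{\chi'}=\cL_{\chi\chi'}$, and classes with coefficients in $\cL_\chi$ pull back to untwisted classes on $\widehat P$.

By Kister's theorem that microbundles contain bundles~\cite{Kister}, $\Delta$ has an open neighborhood $V$ such that $\pr\colon V\to E$ is an $\R^d$--bundle with zero section $\Delta$. We trivialize every $\cL_\chi$ over $V$ by using the sheet which contains $\Delta_1$. The orientation of $X$ gives a Thom class $U\in H^d(V,V\setminus\Delta)$, which by excision is also a class in $H^d(P,P\setminus\Delta;\cL_\chi)$.

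If $\chi$ is acyclic, the Serre spectral sequence of $\pr$ shows that $H^*(P;\cL_\chi)=0$. So there is a unique class
\[
 \omega_\chi\in H^{d-1}(P\setminus\Delta;\cL_\chi)\qquad\text{with}\qquad\delta\omega_\chi=U .
\]
Its pullback $\widehat\omega_\chi$ to $\widehat P\setminus\bigcup_h\Delta_h$ has coboundary $\sum_h\chi(h)U_h$, where $U_h$ is the Thom class of $\Delta_h$. For two acyclic characters, the term $h=1$ cancels in the difference. The exact sequence for removing $\Delta_1$, which has codimension $d$, then shows that $\widehat\omega_\chi-\widehat\omega_{\chi'}$ extends uniquely to a class
\begin{equation}\label{E:Eta}
 \eta_{\chi,\chi'}\in H^{d-1}\Bigl(\widehat P\setminus\bigcup_{h\neq1}\Delta_h\Bigr),\qquad
 \delta\eta_{\chi,\chi'}=\sum_{h\neq1}\bigl(\chi(h)-\chi'(h)\bigr)U_h .
\end{equation}

\begin{definition}
The class $\xi_{\chi,\chi'}\in H^{d-1}(E)$ is the restriction of $\eta_{\chi,\chi'}$ to $\Delta_1\cong E$.
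\end{definition}

By uniqueness, this class is natural under pullback of bundles. Identifying $H^*(E)$ with $H^*(V)$, we have $\omega_\chi-\omega_{\chi'}=\xi_{\chi,\chi'}$ on $V\setminus\Delta$.

\begin{proposition}\label{P:Relation}
Let $\chi_1,\chi_2,\chi_3$ be acyclic characters with $\chi_1\chi_2\chi_3=1$. Then
\[
 \delta(\omega_{\chi_1}\omega_{\chi_2}\omega_{\chi_3})=0\quad\text{in}\quad H^{3d-2}(V,V\setminus\Delta).
\]
If $d$ is even, then $\xi_{\chi_1,\chi_3}\,\xi_{\chi_2,\chi_3}=0$ in $H^{2d-2}(E)$.
\end{proposition}

\begin{proof}
The triple product is an untwisted class on all of $P\setminus\Delta$. By exactness, its coboundary in $H^*(P,P\setminus\Delta)=H^*(V,V\setminus\Delta)$ maps to zero in $H^*(P)$. But this map is injective: by the Thom isomorphism each element of its domain has the form $\pr^*(y)\cup U$, and integration along the fibers of $\pr\colon P\to E$ recovers $y$. This proves the first statement.

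If $d$ is even then $\omega_{\chi_3}$ has odd degree, so its square vanishes on $V\setminus\Delta$. There the triple product is
\[
 (\omega_{\chi_3}+\xi_{\chi_1,\chi_3})(\omega_{\chi_3}+\xi_{\chi_2,\chi_3})\,\omega_{\chi_3}
 =\xi_{\chi_1,\chi_3}\,\xi_{\chi_2,\chi_3}\,\omega_{\chi_3}.
\]
Its coboundary is $\xi_{\chi_1,\chi_3}\xi_{\chi_2,\chi_3}U$, and the Thom isomorphism gives the second statement.
\end{proof}

To extract information about monodromies, we want $\xi$ to vanish on the fiber. Call a pair of acyclic characters \emph{balanced} if $\xi_{\chi,\chi'}=0$ for the bundle $X\to\mathrm{pt}$.

\begin{lemma}\label{L:Balanced}
Let $\chi,\chi'$ be acyclic. Suppose that $H_{d-1}(X;\C)$ is spanned by closed connected bicollared hypersurfaces on each of which both characters are acyclic. Then the pair is balanced.
\end{lemma}

\begin{proof}
Let $L\times\R$ be a bicollar of one of these hypersurfaces. The definitions of $\omega$, $\eta$ and $\xi$ do not require compactness, so they apply to $L\times\R$. By uniqueness, the resulting class $\xi$ is the restriction of the class for $X$. Reflection in $\R$ acts trivially on first homology and reverses the sign of $U$, so it sends $\xi$ to $-\xi$. It also acts trivially on $H^{d-1}(L\times\R)$. Hence $\xi$ vanishes on $L$.
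\end{proof}

Let $E\to S^k$ be an $X$--bundle for which $H^*(E)\to H^*(X)$ is onto. Examples are the bundles $E_\alpha$ and the mapping tori of homeomorphisms acting trivially on homology. The Wang sequence is then short exact:
\[
 0\longrightarrow H^{d-k-1}(X)\longrightarrow H^{d-1}(E)\longrightarrow H^{d-1}(X)\longrightarrow0 .
\]
So for a balanced pair, $\xi_{\chi,\chi'}$ is the image of a unique class $\tau_{\chi,\chi'}(E)\in H^{d-k-1}(X)$. When $E$ is the mapping torus of $f$, we write $\tau_{\chi,\chi'}(f)$.

\begin{corollary}\label{C:Commutators}
Let $d=4$. For each balanced pair, $\tau_{\chi,\chi'}$ is a homomorphism to $H^2(X)$ from the subgroup of $\pi_0(\Homeo(X))$ acting trivially on homology.

Moreover, let $\chi_1,\chi_2,\chi_3$ be pairwise balanced with product $1$, and put $\tau_1=\tau_{\chi_1,\chi_3}$ and $\tau_2=\tau_{\chi_2,\chi_3}$. If $\prod_j[f_j,f'_j]=1$ in this subgroup, then
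\[
 \sum_j\bigl(\tau_1(f_j)\cup\tau_2(f'_j)-\tau_1(f'_j)\cup\tau_2(f_j)\bigr)=0 .
\]
\end{corollary}

\begin{proof}
A relation $\prod_j[f_j,f'_j]=1$ gives an $X$--bundle $E$ over a closed oriented surface $Y$, with monodromies $f_j,f'_j$ along a standard symplectic basis. For a balanced pair, $\xi_{\chi,\chi'}$ lies in the first step of the Serre filtration. Its leading term lies in
\[
 E_\infty^{1,2}=E_2^{1,2}=\operatorname{Hom}(H_1(Y),H^2(X)),
\]
and by naturality it sends a loop to $\tau_{\chi,\chi'}$ of its monodromy. Applying this to the relation $[f,f'][f',f]=1$ shows that $\tau_{\chi,\chi'}$ is a homomorphism.

The spectral sequence is multiplicative and $H^6(E)=E_\infty^{2,4}=H^2(Y;H^4(X))$. So $\xi_{\chi_1,\chi_3}\xi_{\chi_2,\chi_3}$ is the cup product of the two leading terms, which is the displayed sum up to sign. It vanishes by Proposition~\ref{P:Relation}.
\end{proof}

\section{From families of arcs to cohomology classes}\label{S:Count}

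We return to the setting of Section~\ref{S:Arcs}, now with $X$ closed, and compute $\tau_{\chi,\chi'}(E_\alpha)$.

Let $\widehat X\to X$ be the cover with group $\Gamma$, and choose a lift $\widehat B$ of $B$. Performing the surgery in every ball $h\widehat B$ gives a cover $\widehat N\to N$, containing lifts $h\widehat C$ and $h\widehat\Sigma$ of $C$ and $\Sigma$. Let $w$ be a path in $N$ from $C$ to $X\setminus B$, and lift it so that it starts on $\widehat C$. For $h\neq1$, let $n_h(w)$ be the intersection number of $h\widehat\Sigma$ with this lift. The ends of the lift cannot lie on $h\widehat\Sigma$. So $n_h(w)$ is invariant under homotopies which keep the two ends in $C$ and in $X\setminus B$.

Given $g\in\Gamma\setminus\{1\}$ and a map $A\colon S^{k+1}\to X\setminus B$, choose a path $w_g$ from the basepoint on $C$ to $A$ as follows. It first runs out to $X\setminus B$ without meeting $\Sigma$, and goes around a loop there representing $g$. It then goes back into the surgered ball, crosses $\Sigma$ once positively, comes out, and proceeds to $A$ inside $X\setminus B$. Thus $n_g(w_g)=1$, and $n_h(w_g)=0$ for all other $h\neq1$. Let $w_g\cdot A\in\pi_{k+1}(N)$ be the class of $A$ based by this path.

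When $d=4$ and $A$ is embedded with trivial normal bundle, the simplest loop with this trace gives one of the barbell diffeomorphisms of Budney and Gabai~\cite{BudneyGabai}; compare~\cite{FGHK}. The double point count in the following proof is the Dax invariant~\cite{Dax}, and the expression $g+g^{-1}$ that it produces for $d=4$ is familiar from Gabai's self-referential disks~\cite{Gabai}. Put
\[
 \kappa_\chi(g)=\chi(g)+(-1)^d\chi(g)^{-1},\qquad m=d-k-1 .
\]

\begin{proposition}\label{P:Formula}
Let $\chi,\chi'$ be a balanced pair, and let $\alpha\in\pi_k(\cE)$ have trace $w_g\cdot A$. Then for every map $F\colon S^m\to X$,
\[
 \langle\tau_{\chi,\chi'}(E_\alpha),[F]\rangle=\epsilon\,\bigl(\kappa_\chi(g)-\kappa_{\chi'}(g)\bigr)\,(A\cdot F),
\]
where $\epsilon=\pm1$ depends only on $d$, $k$ and orientation conventions.
\end{proposition}

\begin{proof}
In this proof $\pm$ stands for a sign of this same universal kind. We build a cycle in $E_\alpha$ out of arcs, express the value of $\xi$ on it as a count of double points, and then do the count.

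\smallskip
\emph{Step 1: a family of arcs in $N$.}
Acyclic characters are nontrivial, and no group is the union of two proper subgroups. So there is an embedded loop $\gamma\subset X\setminus B$ with $\chi(\gamma)\neq1$ and $\chi'(\gamma)\neq1$. The circles $\phi_t(C)$ sweep out a set of dimension at most $d-2$. We may therefore assume that they miss $\gamma$, and that every $\phi_t$ is the identity on a closed tubular neighborhood $\nu\gamma$.

Fix distinct points $x_0,x_1\in\partial\nu\gamma$. Since $2\leq m\leq d-2$, general position lets us assume that $F$ is swept out by a family $F_s$, $s\in S^{m-1}$, of neatly embedded arcs in $X\setminus(B\cup\Int\nu\gamma)$ from $x_0$ to $x_1$. Define embedded arcs in $N$ by
\[
 K_{s,t}=\phi_t^{-1}\circ F_s\colon[0,1]\longrightarrow N,\qquad(s,t)\in S^{m-1}\times B^k .
\]
For $t\in\partial B^k$ these arcs miss $\nu C$ and equal $f_t^{-1}\circ F_s$.

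The arc $K_{s,t}$ meets $C$ exactly when $F_s$ meets $\phi_t(C)$. After a small perturbation, the map $K(s,t,r)=K_{s,t}(r)$ meets $C$ transversely in finitely many points $(s_j,t_j,r_j)$, with the pairs $(s_j,t_j)$ distinct. These points correspond to the intersections of the trace of $\alpha$ with $F$. Their signs $\sigma_j$ agree with the signs of those intersections up to a universal factor. Let $y_j=K(s_j,t_j,r_j)\in C$, and let $w_j$ be the path $u\mapsto\phi_u(y_j)$, where $u$ runs along the segment from $*$ to $t_j$. This path runs inside the trace from $C$ to the $j$th intersection point.

We claim that, for $h\neq1$,
\begin{equation}\label{E:Trace}
 \sum_j\sigma_j\,n_h(w_j)=\pm(A\cdot F)\,n_h(w_g).
\end{equation}
Indeed, since $F$ lies in $X\setminus B$, the left side is a linear function of the $\Z[\pi_1(N)]$--valued intersection number of $\tr(\alpha)$ with $F$. So it can be computed from any representative of $\tr(\alpha)$, and the representative $w_g\cdot A$ gives the right side.

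Next, cut $K_{s_j,t_j}$ at $r_j$ into two paths, both oriented away from $y_j$. Call them $v_j^-$, ending at $x_0$, and $v_j^+$, ending at $x_1$. Then
\begin{equation}\label{E:Halves}
 n_h(v_j^+)=n_h(v_j^-)=n_h(w_j).
\end{equation}
To see this for $v_j^+$, follow the part of $w_j$ from parameter $u$ onwards by $F_{s_j}|_{[r_j,1]}$, and apply $\phi_u^{-1}$ to the result. This is a path from $y_j$ to $x_1$ for every $u$. At $u=t_j$ it is $v_j^+$, and at $u=*$ it is $w_j$ followed by a path in $X\setminus B$. The argument for $v_j^-$ is the same.

\smallskip
\emph{Step 2: a cycle in $E_\alpha$.}
Choose small disjoint balls $Q_j$ about the points $(s_j,t_j)$, and small closed intervals $I_j$ about the $r_j$, with $K(Q_j\times I_j)\subset\nu C$. Then choose a tube $\nu'C\subset\Int\nu C$ so thin that $K^{-1}(\nu'C)$ is a union of $(d-1)$--balls $O_j\subset\Int(Q_j\times I_j)$, each projecting diffeomorphically onto the normal disk of $\nu'C$.

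Extend the identity of $X\setminus\Int\nu S$ radially to an identification of $N\setminus\Int\nu'C$ with $X\setminus\Int\nu'S$, for a thinner tube $\nu'S$ about $S$. Because $B$ is contractible, this extends further to a map $q\colon N\to X$ with $q(\nu'C)\subset\Int B$. Put $J_{s,t}=q\circ K_{s,t}$. These are paths in $X$ from $x_0$ to $x_1$, no longer embedded, and they meet $\nu\gamma$ only at their ends. For $t\in\partial B^k$ we have $f_t\circ J_{s,t}=F_s$. Hence they sweep out a map
\[
 z\colon S^m\times S^k\longrightarrow E_\alpha
\]
over $S^k$, whose restriction to the fiber over the basepoint is $F$. By the definition of $\tau$,
\[
 \langle\xi_{\chi,\chi'},[z]\rangle=\pm\langle\tau_{\chi,\chi'}(E_\alpha),[F]\rangle .
\]

\smallskip
\emph{Step 3: reduction to double points.}
Let $T$ be the triangle $\{0\leq r\leq r'\leq1\}$ and define
\[
 \Phi\colon S^{m-1}\times S^k\times T\longrightarrow\widehat P,\qquad
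 \Phi(s,t,r,r')=\bigl(J_{s,t}(r),\,J_{s,t}(r'),\,[J_{s,t}|_{[r,r']}]\bigr),
\]
where the triple is taken in the fiber over $t$. The domain has dimension $d$. Its boundary is mapped into the complement of $\bigcup_{h\neq1}\Delta_h$, because the paths do not pass through their own endpoints a second time. Over the vertices of $T$ the map is independent of $s$. So the boundary cycle is homologous in this complement to a sum of three maps of $S^m\times S^k$, one for each side of $T$. The side $r=r'$ gives the copy of $z$ in $\Delta_1$.

We claim that $\eta_{\chi,\chi'}$ vanishes on the other two sides. On the side $r=0$ the first point is always $x_0$. Slide it along a radius of $\nu\gamma$ until it lies on $\gamma$. This makes sense in $E_\alpha$ because the $f_t$ fix $\nu\gamma$, and the homotopy misses $\Delta_h$ for $h\neq1$. The new cycle misses $\Delta_1$ as well, so on it $\eta_{\chi,\chi'}=\widehat\omega_\chi-\widehat\omega_{\chi'}$. Its projection to $P\setminus\Delta$ factors through the map
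\[
 \gamma\times S^m\times S^k\longrightarrow P\setminus\Delta
\]
which pairs a point of $\gamma$ with a point of $z$ in the same fiber. The pullbacks of $\cL_\chi$ and $\cL_{\chi'}$ have nontrivial holonomy around the factor $\gamma$, so their cohomology is zero. Thus $\omega_\chi$ and $\omega_{\chi'}$ both pull back to zero. The side $r'=1$ is treated in the same way.

Evaluating the coboundary formula~\eqref{E:Eta} on $\Phi$ now gives
\begin{equation}\label{E:Stokes}
 \langle\xi_{\chi,\chi'},[z]\rangle=\pm\sum_{h\neq1}\bigl(\chi(h)-\chi'(h)\bigr)\,(\Phi\cdot\Delta_h).
\end{equation}

\smallskip
\emph{Step 4: the count.}
Fix $h\neq1$. A point of $\Phi^{-1}(\Delta_h)$ is a double point $J_{s,t}(r)=J_{s,t}(r')$ whose loop represents $h$. Since $K_{s,t}$ is embedded and $q$ is injective outside $\nu'C$, one of $(s,t,r)$ and $(s,t,r')$ lies in some $O_j$. The other parameter then lies outside $I_j$, since otherwise the loop would be contained in $B$. Orient the domain by $(s,t,r,r')$, and co-orient the diagonal by $(x,y)\mapsto y-x$ in an oriented chart.

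Consider first the region where $(s,t,r)\in O_j$ and $r'$ lies to the right of $I_j$. Lift the paths to $\widehat X$ so that $Q_j\times I_j$ goes to $\widehat B$. We are counting coincidences between the point with parameter $r'$ and the translate by $h$ of the point with parameter $r$. There are none on the boundary of the region. Indeed, $J(\partial O_j)$ lies in $\partial\nu'S$ while the second point is outside $\nu'S$, and at the two extreme values of $r'$ the second point is outside $h\widehat B$. This remains true while we deform $J_{s,t}(r')$ to $J_{s_j,t_j}(r')$ by contracting $Q_j$.

The contribution of this region is therefore $(-1)^{d-1}$ times the intersection number of the copy of the singular ball $J(O_j)$ in $h\widehat B$ with the lift of $q\circ v_j^+$. The sign arises because the $d-1$ coordinates of $O_j$ move the point $x$ in $y-x$. Inside $\nu'S$, the boundary of $J(O_j)$ is homologous to $\pm\sigma_jS$. The lifted path avoids the copy of $\nu'S$ in $h\widehat B$, and its ends are outside this ball. So we may replace $J(O_j)$ by $\pm\sigma_jD$, and the intersection number is $\pm\sigma_jn_h(v_j^+)$.

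Now consider the region where $(s,t,r')\in O_j$ and $r$ lies to the left of $I_j$. The same reasoning applies, with two changes. The loop from $r$ to $r'$ runs backwards along $v_j^-$, so $h$ is replaced by $h^{-1}$. Also the sign of a double point is that of
\[
 \det\bigl(\partial_{s,t}J,\,-\dot J(r),\,\partial_{r'}J\bigr)=-\det\bigl(\partial_{s,t}J,\,\partial_{r'}J,\,-\dot J(r)\bigr),
\]
and $-\dot J(r)$ is the tangent vector of $q\circ v_j^-$. So the factor $(-1)^{d-1}$ is replaced by $-1$. Adding the contributions and using~\eqref{E:Halves},
\[
 \Phi\cdot\Delta_h=\pm\sum_j\sigma_j\bigl(n_h(w_j)+(-1)^dn_{h^{-1}}(w_j)\bigr).
\]
Substituting this and~\eqref{E:Trace} into~\eqref{E:Stokes} proves the proposition.
\end{proof}

\section{Nilpotent groups of pseudoisotopies in dimension four}\label{S:Four}

We need one piece of algebra. For integers $1\leq k<l$ and nonzero complex numbers with $z_1z_2z_3=1$, let
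\[
 D_{kl}=\det\begin{pmatrix}
 1&z_1^k+z_1^{-k}&z_1^l+z_1^{-l}\\
 1&z_2^k+z_2^{-k}&z_2^l+z_2^{-l}\\
 1&z_3^k+z_3^{-k}&z_3^l+z_3^{-l}
 \end{pmatrix},
\]
regarded as a Laurent polynomial in $z_1$ and $z_2$.

\begin{lemma}\label{L:Independent}
The $D_{kl}$ are linearly independent, and every exponent in $D_{kl}$ has absolute value at most $k+l$.
\end{lemma}

\begin{proof}
The terms of $D_{kl}$ are $\pm z_a^{\pm k}z_b^{\pm l}$ with $a\neq b$, which gives the bound. The exponent of $z_1$ equals $k+l$ only in the terms $z_1^kz_3^{-l}=z_1^{k+l}z_2^l$ and $z_1^lz_3^{-k}=z_1^{k+l}z_2^k$. So the leading monomial in lexicographic order is $z_1^{k+l}z_2^l$, and this determines $(k,l)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Closed}]
The homotopy sequence of the circle bundle shows that the fiber $u$ is a central element of order $p$ in $\pi_1(X_p)$, with quotient $F_2$. Hence $\pi_1(X_p)\cong\Z/p\times F_2$ and $\Gamma\cong\Z/p\times\Z^2$. The Euler characteristic is zero, so $b_2(X_p)=2$. Since $H_2(\Z/p\times F_2;\Q)=0$, Hopf's theorem shows that spherical classes span $H_2(X_p;\Q)$. The intersection form is nondegenerate, so there is a map $A\colon S^2\to X_p\setminus B$ with $A\cdot A\neq0$. After doubling its homotopy class, we may assume that $A^*TX_p$ is stably trivial.

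Call a character \emph{admissible} if $\chi(u)\neq1$. Such a character is acyclic on a fiber. By the Serre spectral sequence it is acyclic on $X_p$, and also on the two lens spaces lying over the spheres $\{\mathrm{pt}\}\times S^2$. These lens spaces span $H_3(X_p;\C)$, because $H^1(X_p)$ is pulled back from the base. By Lemma~\ref{L:Balanced}, any two admissible characters form a balanced pair.

Let $g$ generate one of the $\Z$ factors of $\Gamma$. By Lemma~\ref{L:Realize}, for every $k\geq1$ there is an $\alpha_k\in\pi_1(\cE)$ with trace $w_{g^k}\cdot A$. By Lemma~\ref{L:Nilpotent}, sending the $k$th generator $e_k$ to $\Psi(\alpha_k)$ defines a homomorphism $\cN_\infty\to\pi_0(\PD(X_p))$. The diffeomorphism $f_k=f_{\alpha_k}$ is homotopic to the identity. Since spherical classes span $H_2(X_p;\C)$, Proposition~\ref{P:Formula} gives
\begin{equation}\label{E:Tau}
 \tau_{\chi,\chi'}(f_k)=\epsilon\,\bigl(\kappa_\chi(g^k)-\kappa_{\chi'}(g^k)\bigr)\,A^\vee
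\end{equation}
for all admissible $\chi,\chi'$, where $A^\vee$ is the Poincar\'e dual of $A$.

Every element of $\cN_\infty$ is a finite product $\prod_ke_k^{m_k}\prod_{k<l}[e_k,e_l]^{m_{kl}}$. Suppose that such an element is trivial in $\pi_0(\Homeo(X_p))$. Applying the homomorphisms $\tau_{\chi,\chi'}$ and using~\eqref{E:Tau}, we find that
\begin{equation}\label{E:Linear}
 \sum_km_k(z^k+z^{-k})\quad\text{has the same value at all $z=\chi(g)$ with $\chi$ admissible.}
\end{equation}
Every nonzero $z$ arises in this way, so all the $m_k$ vanish.

Our element is now a product of commutators. Let $\chi_1,\chi_2,\chi_3$ be admissible with product $1$, and let $z_a=\chi_a(g)$. In the notation of Corollary~\ref{C:Commutators}, equation~\eqref{E:Tau} says that $\tau_1(f_k)\cup\tau_2(f_l)-\tau_1(f_l)\cup\tau_2(f_k)$ evaluates to $(A\cdot A)D_{kl}$, as one sees by subtracting the last row of the matrix from the other two. So that corollary gives
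\begin{equation}\label{E:Quadratic}
 \sum_{k<l}m_{kl}D_{kl}(z_1,z_2)=0 .
\end{equation}
Let $\zeta=e^{2\pi\sqrt{-1}/p}$. We can take the values of the three characters on $u$ to be $\zeta,\zeta,\zeta^{-2}$, none of which is $1$ since $p\geq3$, and choose $z_1,z_2\in\C^\times$ freely. By Lemma~\ref{L:Independent}, all the $m_{kl}$ vanish.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Cyclic}]
Let $X'$ be the complement in $X_p$ of open tubular neighborhoods of the two lens spaces. It is a circle bundle over $S^3$ minus four open balls, with Euler number $\pm p$ on each boundary sphere. So $\pi_1(X')\cong\Z/p$, generated by $u$. Since lens spaces are rational homology spheres, $H_2(X';\Q)\to H_2(X_p;\Q)$ is onto, and so the intersection form of $X'$ is nonzero.

The base of $X'$ is a $3$--ball with three $2$--handles attached. Hence $X'$ is obtained from $S^1\times B^3$ by attaching three $2$--handles and three $3$--handles, and the $S^1$ factor represents $u$. Using handle slides to run the Euclidean algorithm, we arrange that the three attaching circles represent $\pm p,0,0$ in $\pi_1(S^1\times B^3)$. The last two handles then give classes $a,a'$ which generate $H_2(X';\Z)$. One of $a$, $a'$ and $a+a'$ has nonzero square, so after at most one more slide we may assume that $a\cdot a\neq0$. Let $X''$ be the union of $S^1\times B^3$ with the handle giving $a$. Then $X''\simeq S^1\vee S^2$.

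Repeat the construction in the previous proof inside $X''$, with $A$ representing $2a$, with $g=u$, and with $1\leq k\leq n$. This gives a homomorphism $\cN_n\to\pi_0(\PD(X''))$. Pseudoisotopies, homeomorphisms and isotopies rel boundary all extend by the identity from $X''$ to $X'$ and from $X'$ to $X_p$. It therefore suffices to prove injectivity into $\pi_0(\Homeo(X_p))$. We argue as before, except that now $\chi(g)$ ranges over the nontrivial $p$th roots of unity.

In~\eqref{E:Linear}, subtracting the common value leaves a Laurent polynomial with exponents in $[-n,n]$ and with $p-1>2n$ nonzero roots. So all the $m_k$ vanish. Next, \eqref{E:Quadratic} shows that
\[
 (1-z_1)(1-z_2)(1-z_1z_2)\sum_{k<l}m_{kl}D_{kl}(z_1,z_2)
\]
vanishes at all pairs of $p$th roots of unity. The exponents of each variable lie in $[-2n+1,2n+1]$. If $p>4n$, this polynomial is therefore zero, and Lemma~\ref{L:Independent} shows that all the $m_{kl}$ vanish.

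If $n=2$ and $p\geq6$, we need only one point at which $D_{12}\neq0$. Now $D_{12}$ is the Vandermonde determinant of the three numbers $z_a+z_a^{-1}$, and these are distinct for $(z_1,z_2,z_3)=(\zeta,\zeta^2,\zeta^{-3})$.
\end{proof}

\section{Samelson products in higher dimensions}\label{S:High}

In higher dimensions the torus is replaced by a product of two spheres. The only other change is that, when $d$ is odd, we need to combine several instances of the relation.

\begin{proof}[Proof of Theorem~\ref{T:High}]
Put $k=i-1$ and $l=d-i-1$. Then $1\leq k\leq l\leq d-3$, $l\geq2$ and $k+l=d-2$. Let $u$ generate $\Gamma=\Z/6$, let $\zeta=e^{\pi\sqrt{-1}/3}$, and define $\chi_j(u)=\zeta^j$ for $1\leq j\leq5$. These characters are acyclic, since $\Gamma$ acts trivially on the cohomology of the universal cover of $M$. They are pairwise balanced, since $H^{d-1}(M)=0$.

Let $A\colon S^i\to M$ be the inclusion of the first factor, and let $A'\colon S^{d-i}\to M$ be the universal cover of the second. Both pull $TM$ back to a stably trivial bundle, and $A\cdot A'=\pm6$. Together they span the rational homology of $M$ in degrees strictly between $0$ and $d$. Take the ball $B$ disjoint from both. By Lemma~\ref{L:Realize} there are $\alpha\in\pi_k(\cE)$ and $\beta\in\pi_l(\cE)$ with traces $w_u\cdot A$ and $w_{u^2}\cdot A'$. We claim that $\Psi(\alpha)$ and $\Psi(\beta)$ are the required elements.

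Suppose instead that their Samelson product has finite order in $\pi_{d-4}(\Homeo(M))$. The product is linear in $\beta$. So, after replacing $\beta$ and $A'$ by a common positive multiple, we may assume that it is zero. This product is the obstruction to extending the bundles $E_\alpha$ and $E_\beta$ from $S^k\vee S^l$ over the top cell of $S^k\times S^l$. We therefore obtain an $M$--bundle $E\to S^k\times S^l$ which extends both.

The restriction map
\[
 H^{d-1}(E)\longrightarrow H^{d-1}(E_\alpha)\oplus H^{d-1}(E_\beta)
\]
is injective. Indeed, $H^{d-1}(E,E_\alpha\cup E_\beta)\cong H^1(M)=0$, and the Mayer--Vietoris sequence of $E_\alpha\cup E_\beta$ is short exact because $E_\alpha$ is fiber homotopy trivial.

Write $\xi_j=\xi_{\chi_j,\chi_3}$. By Proposition~\ref{P:Formula}, the image of $\xi_j$ under this restriction is
\[
 \Bigl(\bigl(\kappa_{\chi_j}(u)-\kappa_{\chi_3}(u)\bigr)x_\alpha,\ \bigl(\kappa_{\chi_j}(u^2)-\kappa_{\chi_3}(u^2)\bigr)y_\beta\Bigr),
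\]
where $x_\alpha$ and $y_\beta$ are, up to fixed signs, the images in the Wang sequences of the Poincar\'e duals of $A$ and $A'$. The pairs of coefficients for $j=1$ and $j=2$, listed below, are linearly independent. So there are classes $x,y\in H^{d-1}(E)$ which restrict to $(x_\alpha,0)$ and $(0,y_\beta)$, and injectivity gives
\[
\begin{array}{lll}
 \xi_1=3x-3y, & \xi_2=x-3y & \text{if $d$ is even,}\\[2pt]
 \xi_1=-\xi_5=\sqrt{-3}\,(x+y),\quad & \xi_2=-\xi_4=\sqrt{-3}\,(x-y)\quad & \text{if $d$ is odd.}
\end{array}
\]

The class $x$ vanishes over $\{\mathrm{pt}\}\times S^l$, and hence over $W\times S^l$ for every contractible open set $W\subset S^k$. Two such sets cover $S^k$, so $x^2=0$. Similarly $y^2=0$. On the other hand, $x$ and $y$ lie in steps $k$ and $l$ of the Serre filtration. Up to sign, their leading terms are the generator of $H^k(S^k)$ times the dual of $A$, and the generator of $H^l(S^l)$ times the dual of $A'$. It follows that $\langle xy,[E]\rangle=\pm A\cdot A'\neq0$.

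If $d$ is even, then $x$ and $y$ anticommute and $\xi_1\xi_2=-6xy\neq0$. As $\chi_1\chi_2\chi_3=1$, this contradicts Proposition~\ref{P:Relation}.

If $d$ is odd, all our classes have even degree. Put $\omega=\omega_{\chi_3}$, so that $\omega_{\chi_j}=\omega+\xi_j$ on $V\setminus\Delta$. Apply Proposition~\ref{P:Relation} to the triples of indices $(1,2,3)$ and $(5,4,3)$ and add the results. Then do the same with $(2,2,2)$ and $(4,4,4)$. This gives
\[
 \delta(\omega^3)+\xi_1\xi_2\,U=0\qquad\text{and}\qquad\delta(\omega^3)+3\xi_2^2\,U=0,
\]
and so $\xi_1\xi_2=3\xi_2^2$. But $\xi_1\xi_2=0$, while $\xi_2^2=6xy\neq0$. This contradiction completes the proof.
\end{proof}

\end{document}
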